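# The propositional logic of Kleene realizability is not arithmetical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the set of realizable propositional formulas is not arithmetical. In particular, it is neither decidable nor recursively axiomatizable. We determine the exact complexity of its four standard versions and show that they are pairwise distinct. One of them, the propositional logic of the effective topos, is $\Pi^1_1$-complete. The proof adapts the self-referential queries that Westrick used to characterize the diamond operator on Weihrauch degrees.

## 1. Introduction

Write $e\cdot x$ for the result of program $e$ on input $x$. A *valuation* $V$ assigns subsets of $\mathbb N$ to finitely many propositional variables. It extends to formulas by Kleene's clauses [4]:

$$
\begin{aligned}
V(\bot)&=\emptyset,\\
V(\varphi\wedge\psi)&=\{\langle x,y\rangle: x\in V(\varphi),\ y\in V(\psi)\},\\
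V(\varphi\vee\psi)&=\{\langle0,x\rangle:x\in V(\varphi)\}\cup\{\langle1,y\rangle:y\in V(\psi)\},\\
V(\varphi\to\psi)&=\{e: e\cdot x\text{ halts and lies in }V(\psi)\text{ for all }x\in V(\varphi)\}.
\end{aligned}
$$

Substituting arithmetical sentences for the variables gives a valuation, in which each variable receives the set of realizers of its sentence. There are four standard notions of a realizable propositional formula (see [2, 9, 10]).

- $\mathsf R_{\rm abs}$ (*absolutely realizable*): one number lies in $V(\varphi)$ for every $V$. This is the propositional logic of the effective topos [3].
- $\mathsf R_{\rm uni}$ (*uniformly realizable*): one number realizes every closed arithmetical instance.
- $\mathsf R_{\rm eff}$ (*effectively realizable*): a realizer can be computed from each closed arithmetical instance.
- $\mathsf R_{\rm irr}$ (*irrefutable*): the universal closure of every arithmetical instance is realizable.

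Clearly $\mathsf R_{\rm abs}\subseteq\mathsf R_{\rm uni}\subseteq\mathsf R_{\rm eff}\subseteq\mathsf R_{\rm irr}$. Our metatheory is classical.

**Previous results.** Rose [11] showed in 1953 that some realizable formula is not intuitionistically provable. Describing the realizable formulas has been an open problem since then; see Plisko's survey [10]. The positive fragment is intuitionistic (see [2, 5]), which gives PSPACE-hardness by Statman's theorem [12]. I know of no stronger lower bound. In November 2026, Onoprienko and Vereshchagin [5] recorded that decidability was unknown even for their extension of $\mathsf R_{\rm eff}$ by modalities.

For *predicate* formulas, Plisko proved nonarithmeticity, separated variants of realizability, and proved $\Pi^1_1$-completeness of the absolute version [7, 8, 9]. Those proofs use the quantifiers to describe arithmetic. Almeida and Knudstorp [1] and Pawlowski [6] recently proved that a different propositional logic, Medvedev's logic of finite problems, is undecidable. That logic is $\Pi^0_1$-complete.

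**New results.** Completeness below refers to computable many-one reductions.

**Theorem 1.**

1. True arithmetic reduces to every set of formulas between $\mathsf R_{\rm abs}$ and $\mathsf R_{\rm irr}$. Hence no such set is arithmetical.
2. $\mathsf R_{\rm abs}$ is $\Pi^1_1$-complete.
3. $\mathsf R_{\rm irr}$ is $\Pi^0_1(\emptyset^{(\omega)})$-complete.
4. $\mathsf R_{\rm uni}$ and $\mathsf R_{\rm eff}$ are $\Sigma^0_2(\emptyset^{(\omega)})$-complete.
5. $\mathsf R_{\rm abs}\subsetneq\mathsf R_{\rm uni}\subsetneq\mathsf R_{\rm eff}\subsetneq\mathsf R_{\rm irr}$.

All five parts follow from one construction. We identify sets with their characteristic functions, and write $V''$ for the double jump of the join of the sets assigned by $V$.

**Theorem 2.** From an arithmetical formula $\eta(k,X)$, with a set variable $X$, and an arithmetical definition of a set $A$, one can compute a propositional formula $\chi$ with the following properties.

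**(a)** From an index of a total computable $\beta:\mathbb N\to\{0,1\}$ one can compute a number $r_\beta$ such that, for every valuation $V$: if $\beta(k)=A(k)$ whenever $\eta(k,X)$ holds for some $X\le_TV''$, then $r_\beta\in V(\chi)$.

**(b)** There are valuations $V^{k,X}_e$, defined by arithmetical formulas in $k,X,e$, and a partial computable function $\delta$ such that: if $\eta(k,X)$ holds and $f\cdot e\in V^{k,X}_e(\chi)$ for all $e$, then $\delta(k,f)=A(k)$.

**Method.** Westrick [13] proved that if a Weihrauch problem has a computable instance and two consecutive uses of it reduce to one, then any finite number of uses reduce to one. She obtains from the recursion theorem a query that contains the code of the whole subsequent computation. Induction on the well-founded tree of possible histories shows that the query is legal. The answer is unpacked afterwards.

We use this scheme with a realizer of a propositional hypothesis in place of the Weihrauch reduction. Section 6 builds the self-referential queries. Lemma 8 unpacks their answers, and Lemma 10 is the induction step over histories.

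Three other ideas are borrowed. Cutting off a function at the halting time of a computation that receives it comes from the Kreisel–Lacombe–Shoenfield–Ceitin continuity theorem. Excluding nonstandard models by Tennenbaum's argument follows Plisko. Representing tuples by points of disjoint sorts was suggested by [1, 6].

## 2. Proof of Theorem 1 from Theorem 2

We use two standard facts.

First, the set of realizers of an arithmetical sentence is computable from $\emptyset^{(n)}$. Here $n$ can be computed from the sentence and does not depend on the numerals in it.

Second, every arithmetically defined family of valuations $V_{\vec n}$ arises, up to uniform computable translation of realizers, from an arithmetical instance with free variables $\vec n$. Indeed, substitute $\exists x\,\neg\neg\alpha_p(x,\vec n)$ for $p$, where $\alpha_p$ defines $x\in V_{\vec n}(p)$ without using $\vee$ or $\exists$. An instance of $\neg\neg\alpha_p$ is realized by every number if it is true, and by none otherwise.

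Put $O_n=\{\langle i,x\rangle:i\le n,\ x\in\emptyset^{(i)}\}$. The relation $X=O_n$ is arithmetical in $n$ and $X$. Under the usual conventions, the first $n$ steps of a computation are the same with oracle $O_n$ as with oracle $\emptyset^{(\omega)}$. The upper bounds in (2)–(4) follow by counting quantifiers.

**Parts (1)–(3).** Take $A=\emptyset'$ and let $\eta(X)$ not mention $k$. By (a), if $\eta$ has no solution then $\chi\in\mathsf R_{\rm abs}$, and if it has no arithmetical solution then $\chi\in\mathsf R_{\rm uni}$. If $X$ is a solution, then by (b) no computable function of $(k,e)$ selects members of $V_e^{k,X}(\chi)$, because $A$ is not computable. Therefore

$$
\begin{aligned}
\chi\in\mathsf R_{\rm abs}&\iff\eta\text{ has no solution},\\
\chi\in\mathsf R_{\rm irr}&\iff\eta\text{ has no arithmetical solution}.
\end{aligned}
$$

This proves (2). Taking $\eta$ to be the negation of a first-order sentence proves (1). For (3), let $\eta$ say that, for some $n$, $X=O_n$ and a given machine halts within $n$ steps with oracle $X$.

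**Part (4).** Whether a machine enumerates a finite set with oracle $\emptyset^{(\omega)}$ is a $\Sigma^0_2(\emptyset^{(\omega)})$-complete problem. Take $A=\emptyset''$. Let $\eta(k,X)$ say that, for some $n$, $X=O_n$ and the machine enumerates at least $k$ numbers within $n$ steps with oracle $X$.

If the set is finite, only finitely many $k$ have solutions. Some computable $\beta$ agrees with $A$ on these, so $\chi\in\mathsf R_{\rm uni}$.

Suppose the set is infinite and $\chi\in\mathsf R_{\rm eff}$. From $k,n$ we can compute $f_{k,n}$ with $f_{k,n}\cdot e\in V^{k,O_n}_e(\chi)$ for all $e$. For each $k$, (b) gives $\delta(k,f_{k,n})=A(k)$ for all large $n$. Thus $A(k)=b$ if and only if, for all large $n$, the computation $\delta(k,f_{k,n})$ does not halt with value $1-b$. This makes $\emptyset''$ a $\Delta^0_2$ set, a contradiction.

**Part (5).** The first and third inclusions are strict by (2)–(4). For the second, take $A=\emptyset'$. Let $t(k)$ be the halting time of $k\cdot k$, or $0$ if it diverges, and let $\eta(k,X)$ say $X=O_{t(k)}$. Every $k$ has an arithmetical solution, so by (b) a uniform realizer would make $A$ computable.

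However, from a closed instance we can compute $n$ with $V\le_T\emptyset^{(n)}$. If $O_{t(k)}\le_TV''$, then $t(k)\le n+2$. So (a) applies to the function $\beta$ that tests for halting within $n+2$ steps. Hence $\chi\in\mathsf R_{\rm eff}$. ∎

The rest of the paper proves Theorem 2. Fix $\eta$ and $A$.

## 3. A many-sorted normal form

Let $\theta$ be the sentence of arithmetic, with extra unary predicates $Y,X,X_0,X_1$, that says:

> for some $k$, we have $Y=\{k\}$, $\eta(k,X)$, $X_{A(k)}=\mathbb N$ and $X_{1-A(k)}=\emptyset$.

Fix two disjoint, computably inseparable c.e. sets, defined by $\exists s\,\alpha_0(n,s)$ and $\exists s\,\alpha_1(n,s)$ with $\alpha_0,\alpha_1$ bounded. Define

$$B(d,n)\iff\exists s\le d\,\bigl(\alpha_0(n,s)\wedge\forall s'\le s\ \neg\alpha_1(n,s')\bigr).$$

If $d$ is a nonstandard element of a model of Robinson arithmetic $Q$, then $\{n\in\mathbb N:B(d,\bar n)\}$ separates the two sets, and so is not computable. This uses only that $Q$ decides bounded sentences, proves that each numeral is comparable with every element, and proves that only the expected numerals lie below a numeral.

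Let $\theta^+$ be the conjunction of $Q$, $\theta$ and the definition of $B$. Write it in a relational language, with symbols $Z$ for zero, $S$ for successor, and the graphs of addition and multiplication, and include the axioms saying that these are graphs. Write $\approx$ for equality. Using extra variables, arrange that no atom repeats a variable. Let the variables be among $v_i$, $i\in I=\{1,\dots,\ell\}$, where $\ell\ge9$.

Now let each $v_i$ range over its own sort $i$. Regard every atom of the language in distinct variables $v_i$, including $v_i\approx v_j$, as a separate relation symbol. Let $\Theta$ be the conjunction of $\theta^+$, read in this way, with the universal closures of

$$
\begin{gathered}
v_i\approx v_j\to v_j\approx v_i,\qquad v_i\approx v_j\wedge v_j\approx v_l\to v_i\approx v_l,\\
\exists v_j\ v_i\approx v_j,\qquad v_i\approx v_j\to(\alpha\leftrightarrow\alpha[v_j/v_i]).
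\end{gathered}
$$

Here $i,j,l$ are distinct and $\alpha$ is any atom not containing $v_j$.

**Lemma 3.** Let $M\models\Theta$ have nonempty sorts. The connected components of $\approx$ form a one-sorted model $\bar M$ of $\theta^+$. Each component meets every sort, and an atom holds in $M$ exactly when it holds of the corresponding components.

*Proof.* The third axiom shows that each component meets every sort.

Suppose that $x,y$ have different sorts and are connected but not adjacent. By transitivity, a shortest path between them alternates between two sorts. Take a neighbour of $x$ in a third sort. By transitivity it is adjacent to every vertex of the path. Hence $x\approx y$, a contradiction. So $\approx$ expresses equality of components.

Every other relation has arity at most three. Consider two choices of representatives for its arguments, each using distinct sorts. Since $\ell\ge9$, there is a third choice using none of the sorts in either. Replacing one argument at a time shows that all three choices give the same truth value. Thus $\bar M$ is well defined, and induction on formulas gives $\bar M\models\theta^+$. ∎

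We next eliminate nested quantifiers. Write $\Theta$ with $\exists$ as its only quantifier. For each subformula $\exists v_j\psi$, add a symbol $E$ with arguments $(v_i)_{i\ne j}$ and a symbol $E'$ with arguments $(v_i)_{i\in I}$. For any subformula $\psi$, obtain $\psi^\circ$ by replacing its maximal existential subformulas with their symbols $E$.

Call the resulting finite signature $\Sigma$. Each $R\in\Sigma$ has one argument of each sort in a nonempty set $I_R\subseteq I$. A *full tuple* has one element of each sort. Its *type* is the set of symbols that hold on the relevant coordinates. Thus types are subsets of $\Sigma$, which we also read as truth assignments.

Let $C_2$ be the set of types that satisfy, for all distinct $i,j,i',j'$,

$$
\begin{gathered}
Z(v_i)\wedge Z(v_j)\to v_i\approx v_j,\\
v_i\approx v_j\wedge S(v_i,v_{i'})\wedge S(v_j,v_{j'})\to v_{i'}\approx v_{j'},\\
v_i\approx v_j\to\bigl(Y(v_i)\leftrightarrow Y(v_j)\bigr)\wedge\bigl(B(v_{i'},v_i)\leftrightarrow B(v_{i'},v_j)\bigr).
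\end{gathered}
$$

Let $C_1\subseteq C_2$ consist of those types that also satisfy $\Theta^\circ$ and, for every subformula $\exists v_j\psi$, both $\psi^\circ\to E$ and $E\wedge E'\to\psi^\circ$.

A *demand* is a pair $(R,j)$ with $j\in I_R$. When a demand is under discussion, $J$ denotes $I_R\setminus\{j\}$. A structure *meets* the demand if for every $\vec x=(x_i)_{i\in J}$ there is $y$ of sort $j$ with $R(\vec x,y)$.

Let $\mathcal D$ consist of the demands $(E',j)$ for the subformulas $\exists v_j\psi$, together with all $(Z(v_j),j)$ and $(S(v_i,v_j),j)$. For $b\in\{0,1\}$, let $\mathcal D_b=\mathcal D\cup\{(X_b(v_1),1)\}$.

A structure that has nonempty sorts, has all its types in $C_1$, and meets $\mathcal D$ satisfies $\Theta$. Indeed, $\psi\leftrightarrow\psi^\circ$ holds in it by induction on $\psi$.

An *$(i,j)$-chain of length $n$* is a sequence $x_0,\dots,x_n$ of alternating sorts $i,j,i,\dots$ with $Z(x_0)$ and $S(x_l,x_{l+1})$ for $l<n$. A *test* is one of the predicates $Y(\cdot)$ and $B(d,\cdot)$, where $d$ has sort $5$. Induction along the chains gives:

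> **(∗)** In a structure with nonempty sorts and all types in $C_2$, every test has the same value at the endpoints of a $(1,2)$-chain and a $(3,4)$-chain of equal length.

**Lemma 4.** There are uniformly computable $\Sigma$-structures $N^k$ with every sort equal to $\mathbb N$ and all types in $C_2$. They have substructures $M^{k,X}$ with nonempty sorts, defined arithmetically in $k,X$, such that if $\eta(k,X)$ holds, then $M^{k,X}$ has all types in $C_1$ and meets $\mathcal D_{A(k)}$.

*Proof.* Consider first the *standard structure* for $k,X$. Every sort is $\mathbb N$, the arithmetical symbols have their usual meaning, $Y=\{k\}$, $X_{A(k)}=\mathbb N$ and $X_{1-A(k)}=\emptyset$. Interpret $E$ as $\exists v_j\psi$ and $E'$ as $(\exists v_j\psi)\to\psi$. If $\eta(k,X)$ holds, this structure has all types in $C_1$ and meets $\mathcal D_{A(k)}$.

The elements of each sort of $N^k$ are codes of finite $\Sigma$-structures whose sorts all equal $\{0,\dots,n\}$ for some $n$. Call $n$ the *value* of the code. Evaluate $\approx,Z,S,B,Y$ on values in the standard way, with $Y=\{k\}$. This puts all types in $C_2$. Evaluate every other symbol on the values of its arguments, inside the finite structure coded by the first argument of largest value.

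Let $M^{k,X}$ consist of the codes of the restrictions of the standard structure to the sets $\{0,\dots,n\}$. The value map is an isomorphism from $M^{k,X}$ onto the standard structure. ∎

## 4. The formula

Let $\Omega=\{o_1,o_2\}\cup I$ be the set of *statuses*. Choose finitely many propositional variables and a surjection from their truth assignments onto $\Omega$. Reading nonempty sets as true gives each valuation a status.

For $\Gamma\subseteq\Omega$, let $[\Gamma]$ be the double negation of a Boolean formula expressing that the status lies in $\Gamma$. Nonemptiness of realizer sets obeys the classical truth tables. Hence $V([\Gamma])$ is $\mathbb N$ if the status lies in $\Gamma$, and $\emptyset$ otherwise. We call $[\Gamma]$ true or false accordingly.

Take further variables $q_i$ ($i\in I$), $p_\tau$ ($\tau\subseteq\Sigma$), $m$, and $u_{\lambda b}$ ($\lambda\in\{1,2\}$, $b\in\{0,1\}$). Abbreviate

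$$
\begin{gathered}
\epsilon_0=[\Omega],\qquad\epsilon_1=[\Omega\setminus\{o_1\}],\qquad\epsilon_2=[I],\\
\nu_i=[\Omega\setminus\{i\}],\qquad\mu_j=([\{j\}]\to m),\\
\Box^\lambda_\Gamma\psi=([\{o_\lambda\}\cup\Gamma]\to\psi),\qquad
\operatorname{Later}(\psi)=\epsilon_1\vee(\epsilon_1\to\epsilon_2\vee\psi).
\end{gathered}
$$

We write $\Box_i^\lambda$ for $\Box_{\{i\}}^\lambda$. The *hypotheses* are the following formulas, where $\lambda\in\{1,2\}$, $\sigma$ and $\tau$ are types, and $R\in\sigma\setminus\tau$ in Loc:

$$
\begin{aligned}
\mathrm{Clock}_\lambda:\quad&\epsilon_\lambda\to u_{\lambda0}\vee u_{\lambda1},\\
\mathrm{Conv}_i:\quad&\Box^1_iq_i\to\epsilon_1\vee q_i,\\
\mathrm{Type}_\lambda:\quad&\epsilon_{\lambda-1}\wedge\bigwedge_{i\in I}\Box^\lambda_iq_i\to\epsilon_\lambda\vee\bigvee_{\tau\in C_\lambda}p_\tau,\\
\mathrm{Loc}_{\lambda,R,\sigma,\tau}:\quad&\epsilon_{\lambda-1}\wedge\Box^\lambda_{I_R}p_\sigma\wedge\Box^\lambda_{I_R}p_\tau\to\epsilon_\lambda\vee\bigvee_{i\in I_R}\nu_i.
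\end{aligned}
$$

For each demand $(R,j)$ there is also a hypothesis $\mathrm{Wit}_{R,j}$:

$$
\bigwedge_{i\in J}\Box^1_iq_i\ \wedge\ \Bigl(\Box^1_jq_j\to\operatorname{Later}\bigl(\nu_j\vee\bigvee_{\tau\not\ni R}\Box^2_{I_R}p_\tau\bigr)\Bigr)
\ \to\ \operatorname{Later}\bigl(\mu_j\vee\bigvee_{i\in J}\nu_i\bigr).
$$

Let $H$ be the conjunction of all Clock, Conv, Type and Loc hypotheses and the Wit hypotheses for $\mathcal D$. Let $H_b$ be the Wit hypothesis for $(X_b(v_1),1)$. Define

$$
\begin{aligned}
G_2&=(\epsilon_2\to u_{20})\vee(\epsilon_2\to u_{21})\vee\bigvee_{j\in I}\mu_j,\\
G_1&=(\epsilon_1\to u_{10})\vee(\epsilon_1\to u_{11})\vee(\epsilon_1\to G_2),\\
\chi&=H\to(H_0\to G_1)\vee(H_1\to G_1).
\end{aligned}
$$

The intended picture is a process that starts in phase $o_1$, may move to phase $o_2$, and may then choose a sort and a hidden element of that sort. A realizer of $q_i$ is a guess at the hidden element, which must be right if the sort is $i$. A realizer of $p_\tau$ is a tuple of such guesses having type $\tau$. A realizer of $m$ must avoid the hidden element.

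**Conventions.** A number is *valid for* $\psi$ if it lies in $V(\psi)$. For a disjunction, $(\psi:w)$ denotes the number that selects the disjunct $\psi$ with content $w$. We omit $w$ when $\psi$ has the form $[\Gamma]$. A computation *answers* if it halts with a number of the required shape. Malformed outputs are treated as divergence. We write $\mathbf cw$ for an index of the constant function with value $w$. The realizers of $[\Gamma]\to\psi$ that we construct ignore their argument.

## 5. Proof of Theorem 2(b)

Given $e$, define the status to be $o_1$ if $e\cdot1$ diverges, and $o_2$ if $e\cdot1$ halts but $e\cdot2$ diverges. If both halt, decode $e\cdot2$ as a pair $(b_2,i)\in\{0,1\}\times I$ by a fixed computable surjection, and let the status be $i$. Let $b_1$ be the parity of $e\cdot1$ when it is defined. Let $z=e\cdot3$ if this is defined, and $z=0$ otherwise.

The valuation $V=V^{k,X}_e$ gives the status variables the values $\mathbb N$ or $\emptyset$ so as to produce this status. For the other variables:

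- $V(u_{\lambda b})$ is $\mathbb N$ if $\epsilon_\lambda$ is true and $b=b_\lambda$, and is empty otherwise.
- $V(m)=\mathbb N\setminus\{z\}$.
- $V(q_i)$ is sort $i$ of $M^{k,X}$ at status $o_1$, is $\{z\}$ at status $i$, and is $\mathbb N$ otherwise.
- $V(p_\tau)$ is the set of full tuples $\vec a$ of type $\tau$ in $N^k$, subject to $a_i=z$ if the status is $i\in I$.

**Lemma 5.** From $k,e$ one can compute numbers $h^k_e,h^k_{e,0},h^k_{e,1}$ such that, whenever $\eta(k,X)$ holds, $h^k_e$ is valid for $H$ and $h^k_{e,A(k)}$ is valid for $H_{A(k)}$.

*Proof.* The truth of $\epsilon_\lambda$ is semidecidable from $e$. Suppose $\epsilon_{\lambda-1}$ is true. To realize $\epsilon_\lambda\vee\psi$, it suffices to give a computation that halts at status $o_\lambda$ and whose output, if any, is valid for $\psi$. We then *race* it against $\epsilon_\lambda$: run it in parallel with the semidecision procedure and use whichever finishes first. The Conv, Type and Loc programs below are raced in this way. In each verification we assume that the inputs are valid.

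*Clock.* Wait for $b_\lambda$ and select the corresponding disjunct.

*Conv.* On input $x$, return $x\cdot0$. This is valid at statuses $o_1$ and $i$. At other statuses every number is valid for $q_i$.

*Type.* On inputs $x_i$, compute $a_i=x_i\cdot0$ and the type $\tau$ of $\vec a$ in $N^k$. If $\tau\in C_\lambda$, answer $(p_\tau:\vec a)$. This halts at status $o_\lambda$ by Lemma 4. The answer is valid because $a_i=z$ at status $i$.

*Loc.* On inputs $w,w'$, compute $\vec a=w\cdot0$ and $\vec a'=w'\cdot0$. Find $i\in I_R$ with $a_i\ne a_i'$ and answer $\nu_i$. At status $o_\lambda$ such an $i$ exists, since the tuples disagree about $R$. At status $i\in I_R$ we have $a_i=z=a'_i$, so the answer is never false.

*Wit.* The inputs are $(x_i)_{i\in J}$ and $g$. Race the following computation against $\epsilon_1$. Compute $a_i=x_i\cdot0$ for $i\in J$. Search in parallel for $a_j$ such that $N^k\models R(\vec a)$ and $g\cdot\mathbf ca_j$ selects the second disjunct of Later, with content $\pi$, say. At status $o_1$ this search succeeds, because $M^{k,X}$ meets the demand.

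Now return a program that races the following against $\epsilon_2$. Compute $\pi\cdot0$.

- If it answers $\nu_j$, answer $(\mu_j:\mathbf ca_j)$.
- If it answers $(\Box^2_{I_R}p_\tau:w)$, compute $\vec a'=w\cdot0$. If $a'_j\ne a_j$, answer $(\mu_j:\mathbf ca_j)$. Otherwise find $i\in J$ with $a_i'\ne a_i$ and answer $\nu_i$.

At status $o_2$, the input $\mathbf ca_j$ is vacuously valid for $\Box^1_jq_j$, so $\pi$ is valid and one of the two cases occurs. In the second case, $R$ fails of $\vec a'$ and holds of $\vec a$, so they differ on $I_R$. Thus the computation halts.

The answer $(\mu_j:\mathbf ca_j)$ could be invalid only at status $j$ with $a_j=z$. But then $\mathbf ca_j$ and hence $\pi$ are valid. So $\pi\cdot0$ does not answer $\nu_j$, and in the second case $a'_j=z=a_j$. Hence this answer is not given.

The answer $\nu_i$ could be invalid only at status $i\in J$. Then $\mathbf ca_j$ is vacuously valid, so $\pi$ is valid and $a'_i=z=a_i$. Again the answer is not given.

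None of these programs depends on $X$. ∎

**Lemma 6.** From an index of a partial computable function $F$ one can compute $e$ such that, for all $k,X$, the value $F(e)$ is undefined or lies outside $V_e^{k,X}(G_1)$.

*Proof.* By the recursion theorem, let $e$ begin by computing $F(e)$.

If $F(e)$ selects $\epsilon_1\to u_{1b}$, put $e\cdot1=1-b$. That disjunct then has no realizers.

If $F(e)=(\epsilon_1\to G_2:\gamma)$, put $e\cdot1=0$. Validity now requires $\gamma\cdot0$ to halt and be valid for $G_2$. If it selects $\epsilon_2\to u_{2b}$, let $e\cdot2$ code $(1-b,1)$, so that this disjunct has no realizers. If it equals $(\mu_j:w)$, let $e\cdot2$ code $(0,j)$ and put $e\cdot3\simeq w\cdot0$. Validity would then give $z=w\cdot0\ne z$. ∎

To compute $\delta(k,f)$, define $F(e)$ by computing $(f\cdot e)\cdot h^k_e=\langle b,s\rangle$ and returning $s\cdot h^k_{e,b}$. Take $e$ from Lemma 6, compute the corresponding $b$, and output $1-b$.

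Under the assumptions of (b), the bit $b$ is defined by Lemma 5. If $b=A(k)$, then $F(e)$ is valid for $G_1$, contrary to Lemma 6. Hence $\delta(k,f)=A(k)$. This proves (b).

## 6. A self-referential program

Let $\mathcal E$ be $\mathcal D$, $\mathcal D_0$ or $\mathcal D_1$. Let $h$ be a list of purported realizers of the hypotheses, with one Wit hypothesis for each demand in $\mathcal E$. We refer to its entries by the names of the hypotheses and suppress the dummy arguments for $\epsilon_{\lambda-1}$. We shall define a partial computation $P^{\mathcal E}(h)$ that tries to realize $G_1$. All the objects below are enumerated uniformly in $h$.

**Names.** A number $x$ is an *$i$-name* if $\mathrm{Conv}_i\cdot x$ answers $(q_i:\hat x)$ for some $\hat x$. Names of different sorts are regarded as distinct objects.

**Records.** For each full tuple $\vec x$ of names, run $\mathrm{Type}_1$ on $(x_i)_i$ and $\mathrm{Type}_2$ on $(\mathbf c\hat x_i)_i$. An answer $(p_\tau:w)$ from $\mathrm{Type}_\lambda$ creates a *record* $(\vec x,\tau,w)$ of level $\lambda$.

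**Refutations.** Suppose records $(\vec x,\sigma,w)$ and $(\vec x',\tau,w')$ have the same coordinates in $I_R$, and $R\in\sigma\setminus\tau$. Run $\mathrm{Loc}_{\lambda,R,\sigma,\tau}$ on $(\mathbf cw,\mathbf cw')$ for both values of $\lambda$. An answer $\nu_i$ *refutes* the name $x_i$. Every refuted name is declared *dead*. Queries will supply further dead names.

**Queries.** There is one query for each demand $(R,j)\in\mathcal E$, each tuple of names $\vec x=(x_i)_{i\in J}$, and each index of a c.e. set $U$. Let $U_s$ be the finite set of $j$-names found in $U$ by stage $s$. The query is the computation

$$\mathrm{Wit}_{R,j}\cdot(\vec x,g),$$

where $g$ is defined next. Let $t$ be the running time of the query if it selects the second disjunct of Later, and let $t=\infty$ otherwise.

On input $y$, the program $g$ goes through $s=0,1,2,\dots$. If $y\in U_s$, it selects the second disjunct of Later with content $\pi_y$. Otherwise, if $s=t$, it answers $\epsilon_1$.

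The program $\pi_y$, called a *promise*, waits for the first of three events:

- $\mathrm{Clock}_2\cdot0$ answers. It then answers $\epsilon_2$.
- The name $y$ is declared dead. It then answers $\nu_j$.
- A record $(\vec x',\tau,w)$ appears with $\vec x'$ extending $(\vec x,y)$ and $R\notin\tau$. It then answers $(\Box^2_{I_R}p_\tau:\mathbf cw)$.

If $t<\infty$, the query is *successful*. In that case $g$ is total and returns promises exactly on the finite set $U_t$. Let $\rho$ be the content of the query's answer, and run $\rho\cdot0$. If it answers $\nu_i$, declare $x_i$ dead. If it answers $(\mu_j:w)$, call this a *win*.

This definition refers to itself twice. First fix a tentative index for the c.e. set of dead names, to be used by the promises. The recursion theorem with parameters gives each $g$ its own index, so that it can test whether $s=t$. The resulting set of dead names is c.e. uniformly in $h$ and the tentative index. A second application of the recursion theorem makes the tentative index enumerate exactly this set.

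**Admissible structures.** Let $K$ be a $\Sigma$-structure whose sort $i$ is a possibly empty set of $i$-names. Call $K$ *admissible* if the following hold.

- **(K1)** It contains no dead name.
- **(K2)** For each record $(\vec x,\tau,w)$ and each $R$ whose arguments from $\vec x$ lie in $K$, the relation $R$ holds of them exactly when $R\in\tau$.
- **(K3)** All its full tuples have types in $C_2$.
- **(K4)** For each successful query whose tuple $\vec x$ lies in $K$, some $y\in U_t$ lies in $K$ and satisfies $R(\vec x,y)$.

An *existential formula* is built from literals and $\bot$ by $\wedge,\vee,\exists$, with any number of variables of each sort. Let $D$ be a finite set of names and $\psi$ an existential sentence with parameters in $D$. Write $D\Vdash\psi$ if every admissible structure containing $D$ satisfies $\psi$.

The relation $\Vdash$ is c.e., uniformly in $h$. Indeed, (K1)–(K4), containment of $D$, and failure of $\psi$ together form a c.e. set of finite propositional conditions on the statements "$x\in K$" and "$R(\vec x)$". By compactness, their unsatisfiability is semidecidable.

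**The program.** $P^{\mathcal E}(h)$ waits for the first of two events.

- If $\mathrm{Clock}_1\cdot0$ answers $(u_{1b}:w)$, it outputs $(\epsilon_1\to u_{1b}:\mathbf cw)$.
- If it finds that $\emptyset\Vdash\bot$, it outputs $(\epsilon_1\to G_2:\gamma)$.

The program $\gamma$ also waits for the first of two events. If $\mathrm{Clock}_2\cdot0$ answers $(u_{2b}:w)$, it outputs $(\epsilon_2\to u_{2b}:\mathbf cw)$. If a win $(\mu_j:w)$ appears, it selects $\mu_j$ in $G_2$ with content $w$.

For the rest of this section and the next, fix an **arbitrary** valuation $V$ for which all entries of $h$ are valid. An $i$-name is *valid* if it is valid for $\Box^1_iq_i$. Unless the status is $o_1$ or $i$, every $i$-name is valid.

**Lemma 7.** Suppose the status is not $o_1$.

1. If $(\vec x,\tau,w)$ is a record and $x_i$ is valid for all $i\in I_R$, then $\mathbf cw$ is valid for $\Box^\lambda_{I_R}p_\tau$, for both $\lambda$.
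2. At status $i\in I$, no dead $i$-name is valid.
3. For every win $(\mu_j:w)$, the number $w$ is valid for $\mu_j$.

*Proof.* (1) There is nothing to prove unless the status lies in $\{o_2\}\cup I_R$. In that case the coordinates outside $I_R$ are valid too, and each $\hat x_i$ is valid for $q_i$. So the call that created the record had valid arguments, and $w$ is valid for $p_\tau$.

Part (1) has the following consequence for a successful query.

> **(Q)** Suppose $\vec x$ is valid and, for each valid $y\in U_t$, the promise $\pi_y$ halts without answering a false $\epsilon_2$ or a false $\nu_j$. Then $\rho\cdot0$ halts with a valid answer.

Indeed, outside $U_t$ the program $g$ answers $\epsilon_1$, which is true. The promises for valid $y\in U_t$ are valid by the assumption and (1). Hence $g$ is valid, and so is the query's answer.

At a status in $I$, the formula $\epsilon_2$ is true and $\mathrm{Clock}_2\cdot0$ answers, so every promise halts.

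(2) Suppose the status is $i$ and $x_i$ is a valid $i$-name. Names of other sorts are valid automatically. If $x_i$ was refuted, then by (1) the Loc call had valid arguments, yet it answered the false $\nu_i$. This is impossible. If $x_i$ was declared dead by a query for $(R,j)$, then $j\ne i$, so $\nu_j$ is true. By (Q), $\rho\cdot0$ could not have answered $\nu_i$.

(3) This is vacuous unless the status is $j$. At status $j$, the query's tuple $\vec x$ is valid. By (2), no promise for a valid $y$ answers $\nu_j$. Apply (Q). ∎

**Lemma 8.** If $P^{\mathcal E}(h)$ halts, its output is valid for $G_1$. If it diverges, the status is $o_1$ and an admissible structure exists.

*Proof.* At any status other than $o_1$, the computation $\mathrm{Clock}_1\cdot0$ gives a valid answer. This proves the second assertion, and shows that outputs of the first kind are valid at those statuses. At status $o_1$, every output is vacuously valid.

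It remains to show that $\gamma$ is valid when the status is not $o_1$ and no admissible structure exists. Any output of $\gamma$ is valid, by the validity of $\mathrm{Clock}_2$ and Lemma 7(3). Suppose $\gamma$ diverges. Then $\mathrm{Clock}_2\cdot0$ never answers, so the status is $o_2$ and all names are valid. Also there is no win.

Let $K$ consist of all names that are not dead. Declare $R$ false of a tuple exactly when some record extends that tuple and has $R\notin\tau$. We show that $K$ is admissible, which is a contradiction.

Condition (K1) is clear. A failure of (K2) gives two records that disagree about $R$ on the same arguments from $K$. By Lemma 7(1), the corresponding Loc call with $\lambda=2$ has valid arguments. Since $\epsilon_2$ is false, it refutes one of those names, which is impossible.

For (K3), the $\mathrm{Type}_2$ call for any full tuple has valid arguments. It therefore creates a record with type in $C_2$, and (K2) applies.

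Suppose (K4) fails for a successful query. Then every $y\in U_t$ is dead, or some record extending $(\vec x,y)$ omits $R$. So all these promises halt, and none answers $\epsilon_2$. Since $\nu_j$ is true, (Q) shows that $\rho\cdot0$ gives a valid answer. This answer is not $\epsilon_2$. It therefore produces a win or makes a member of $\vec x$ dead, and both are impossible. ∎

## 7. Divergence yields a standard model

Throughout this section, assume that $P^{\mathcal E}(h)$ diverges. Thus the status is $o_1$ and an admissible structure exists. Since $\epsilon_1$ is false, $\mathrm{Conv}_i$ shows that every number valid for $\Box_i^1q_i$ is an $i$-name.

**Lemma 9.** Let $(R,j)\in\mathcal E$, let $\vec x=(x_i)_{i\in J}$ be valid, and let $U$ be a c.e. set containing every valid $j$-name. Then every admissible structure containing $\vec x$ contains some $y\in U$ with $R(\vec x,y)$.

*Proof.* By (K4), it suffices to show that the corresponding query is successful. Suppose $t=\infty$. Then $g$ returns a promise on every valid $j$-name. At status $o_1$ every promise is vacuously valid, so $g$ is valid. Hence the query halts with a valid answer. Since $\epsilon_1$ is false, it selects the second disjunct, and $t<\infty$ after all. ∎

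Apply the lemma to the demand $(Z(v_j),j)$. Taking $U=\mathbb N$ shows that admissible structures have nonempty sorts. Also, some valid $j$-name is not refuted. Otherwise we could take $U$ to be the set of refuted $j$-names and contradict (K1).

Let $L$ consist of the valid names that are not refuted. Every full tuple from $L$ has a unique record of level 1. Its type $\tau$ lies in $C_1$, and its content is valid for $p_\tau$. If two such tuples agree on $I_R$, their types agree about $R$, since otherwise Loc with $\lambda=1$ would refute a common coordinate.

These records therefore make $L$ a $\Sigma$-structure with nonempty sorts and all types in $C_1$. It has three further properties.

- It depends only on $V$ and the Conv, Type and Loc entries of $h$.
- It is computable from $V''$, since validity of names is $\Pi^0_2(V)$ and refutation is c.e.
- If a literal $\psi$ with parameters in $D$ holds in $L$, then $D\Vdash\psi$, by (K2).

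**Lemma 10.** Let $(R,j)\in\mathcal E$. Let $D\subseteq L$ be finite and contain $\vec x=(x_i)_{i\in J}$, and let $\psi(y)$ be existential with parameters in $D$. Suppose that $D\cup\{y\}\Vdash\psi(y)$ for every $y\in L$ with $L\models R(\vec x,y)$. Then

$$D\Vdash\exists y\,\bigl(R(\vec x,y)\wedge\psi(y)\bigr).$$

*Proof.* Let $U$ be the c.e. set of $j$-names $y$ such that

$$D\cup\{y\}\Vdash\neg R(\vec x,y)\vee\psi(y).$$

It contains the refuted $j$-names, since no admissible structure contains one. It contains the $y\in L$ with $L\models\neg R(\vec x,y)$, by the third property above. It contains the other $j$-names in $L$ by assumption. So it contains every valid $j$-name, and Lemma 9 applies. ∎

For a test $T$, let $\Phi^T_n$ be the existential sentence saying that some $(1,2)$-chain of length $n$ ends in an element satisfying $T$. Let $\Psi^T_n$ say that some $(3,4)$-chain of length $n$ ends in an element satisfying $\neg T$.

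**Proposition 11.** There are $k$ and $X\le_TV''$ such that $\eta(k,X)$ holds and:

1. $k$ is the unique $n$ with $\emptyset\Vdash\Phi^Y_n$;
2. $k$ is the unique $n$ with $L\models\Phi^Y_n$;
3. if $\mathcal E=\mathcal D_b$, then $A(k)=b$.

*Proof.* **Building a model.** Call a finite set $D\subseteq L$ *open* if $D\nVdash\bot$. The empty set is open, and subsets of open sets are open.

Lemma 10 with $\psi=\bot$ says that if every way of supplying a witness makes $D$ non-open, then $D$ is already non-open. So, given an open $D$, a demand $(R,j)\in\mathcal E$ and a tuple $\vec x$ from $D$, there is $y\in L$ such that $L\models R(\vec x,y)$ and $D\cup\{y\}$ is open.

Start from $\emptyset$ and treat all demands and tuples in turn. The union is a substructure $M\subseteq L$ that meets $\mathcal E$ and all of whose finite subsets are open. It can be enumerated with oracle $V''$. Its sorts are nonempty, because it meets the demands for $Z$, and its types lie in $C_1$. Hence $M\models\Theta$, and Lemma 3 gives $\bar M\models\theta^+$.

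The structure $M$ has $(1,2)$-chains and $(3,4)$-chains of every length. The endpoint of a chain of length $n$ represents the numeral $\bar n$ in $\bar M$.

**The model is standard.** Let $T=Y$ and $D=\emptyset$, or let $T=B(d,\cdot)$ and $D=\{d\}$ for some $d\in M$ of sort 5. In either case $D$ is open.

Suppose $\bar M\models T(\bar n)$. Then $L$ contains a $(3,4)$-chain of length $n$ ending in $T$. By (∗), *every* $(1,2)$-chain of length $n$ in $L$ ends in $T$.

We claim that for each $(1,2)$-chain $x_0,\dots,x_l$ in $L$ with $l\le n$,

$$D\cup\{x_0,\dots,x_l\}\Vdash\text{“this chain extends to one of length }n\text{ ending in }T\text{”}.$$

For $l=n$, the sentence is a conjunction of literals true in $L$. The step from $l+1$ to $l$ is Lemma 10 for a successor demand. One more application of Lemma 10, to $(Z(v_1),1)$, gives $D\Vdash\Phi^T_n$.

Symmetrically, $\bar M\models\neg T(\bar n)$ implies $D\Vdash\Psi_n^T$.

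Some admissible structure contains $D$, and by (∗) it cannot satisfy both $\Phi_n^T$ and $\Psi_n^T$. Consequently

$$
\bar M\models T(\bar n)\iff D\Vdash\Phi^T_n,\qquad
\bar M\models\neg T(\bar n)\iff D\Vdash\Psi^T_n.\tag{†}
$$

Both conditions on the right are c.e. Thus $\{n:\bar M\models B(d,\bar n)\}$ is computable for every element $d$ of $\bar M$, since every element has a representative of sort 5. By the choice of $B$, the model $\bar M$ has no nonstandard elements.

**Reading off the solution.** We may now identify $\bar M$ with $\mathbb N$. Since it satisfies $\theta$, we have $Y=\{k\}$ and $\eta(k,X)$ for some $k$. To decide whether $n\in X$ with oracle $V''$, find a chain of length $n$ in $M$ and evaluate $X$ at its endpoint.

Part (1) is (†) for $T=Y$. For part (2), $M\subseteq L$ gives $L\models\Phi^Y_k$. Conversely, if $L\models\Phi_n^Y$, then by (∗) a $(3,4)$-chain of length $n$ in $M$ ends in $Y$, so $n=k$. For part (3), meeting $\mathcal D_b$ makes $X_b$ nonempty, and $\theta$ then gives $A(k)=b$. ∎

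## 8. Proof of Theorem 2(a)

On input $h$, the program $r_\beta$ runs $P^{\mathcal D}(h)$. In parallel, it searches for $n$ with $\emptyset\Vdash\Phi^Y_n$, where $\Vdash$ is defined from $\mathcal D$ and $h$.

- If $P^{\mathcal D}(h)$ halts first, with value $w$, it outputs $(H_0\to G_1:\mathbf cw)$.
- If the search finds $n$ first, it puts $b=1-\beta(n)$ and outputs $(H_b\to G_1:s)$. On input $h'$, the program $s$ runs $P^{\mathcal D}(h)$ and $P^{\mathcal D_b}(h,h')$ in parallel and returns the first value obtained.

Let $V$ satisfy the assumption of (a), and let $h$ be valid for $H$. If $P^{\mathcal D}(h)$ halts, then $r_\beta\cdot h$ halts, and by Lemma 8 either kind of output is valid.

Suppose $P^{\mathcal D}(h)$ diverges. Proposition 11 gives $k$ and $X\le_TV''$ with $\eta(k,X)$, and the search finds exactly $n=k$. By the assumption on $\beta$, we have $b=1-A(k)$.

Let $h'$ be valid for $H_b$, and suppose that $P^{\mathcal D_b}(h,h')$ also diverges. Apply Proposition 11 to this computation. The structure $L$ is unchanged, because the Conv, Type and Loc entries are unchanged. By part (2) we obtain the same $k$, and part (3) gives $A(k)=b$, a contradiction.

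So $s\cdot h'$ halts, and its value is valid for $G_1$ by Lemma 8. Therefore $r_\beta\in V(\chi)$. This completes the proofs of Theorems 2 and 1. ∎

## References

1. R. N. Almeida and S. B. Knudstorp, *Medvedev logic is undecidable*, arXiv:2609.13359 (2026).
2. A. V. Chernov, D. P. Skvortsov, E. Z. Skvortsova and N. K. Vereshchagin, *Variants of realizability for propositional formulas and the logic of the weak law of excluded middle*, Proceedings of CSL 2002.
3. J. M. E. Hyland, *The effective topos*, in The L. E. J. Brouwer Centenary Symposium, North-Holland (1982), 165–216.
4. S. C. Kleene, *On the interpretation of intuitionistic number theory*, J. Symbolic Logic 10 (1945), 109–124.
5. A. Onoprienko and N. Vereshchagin, *Arithmetical and set-theoretic semantics of the logic of problems and propositions*, arXiv:2611.18300 (2026).
6. P. Pawlowski, *Medvedev logic is not decidable. It is $\Pi^0_1$-complete. Who would have guessed?*, arXiv:2609.11576 (2026).
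7. V. E. Plisko, *The nonarithmeticity of the class of realizable predicate formulas*, Math. USSR-Izv. 11 (1977).
8. V. E. Plisko, *Some variants of the notion of realizability for predicate formulas*, Math. USSR-Izv. 12 (1978), 588–604.
9. V. E. Plisko, *Absolute realizability of predicate formulas*, Math. USSR-Izv. 22, 291–308 (Russian original 1983).
10. V. E. Plisko, *A survey of propositional realizability logic*, Bull. Symbolic Logic 15 (2009), 1–42.
11. G. F. Rose, *Propositional calculus and realizability*, Trans. Amer. Math. Soc. 75 (1953), 1–19.
12. R. Statman, *Intuitionistic propositional logic is polynomial-space complete*, Theoret. Comput. Sci. 9 (1979), 67–72.
13. L. Westrick, *A note on the diamond operator*, arXiv preprint (January 2020); Computability 10 (2021).
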